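\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=28mm,bottom=33mm,left=21mm,right=21mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\title{The cubic lattice recovers from fires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
Consider site or bond percolation on $\Z^d$ with parameter $p>p_c$. Remove the infinite cluster, and then give every site or bond a further chance $\delta$ to become occupied. The lattice recovers from fires if, for every $\delta>0$, a new infinite cluster appears once $p$ is close enough to $p_c$. The square lattice does not recover. High-dimensional lattices do, but the proof rests on a one-arm estimate which is false for $d=3$.

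We show that $\Z^3$ recovers from fires, and that as $p\downarrow p_c$ the new infinite cluster attains the density it would have had without the fire. The argument applies to all $d\ge3$. Its only input at the critical point is the recent theorem that there is no infinite cluster there. The main step holds on general graphs of bounded degree: the places where two distinct large clusters come close to each other do not form long curves.
\end{abstract}

\section{Introduction and statement of the main results}

\subsection{Introduction to forest-fire models}

In the forest-fire model of B.\ Drossel and F.\ Schwabl \cite{DS}, the vertices of a graph become occupied at rate $1$ and are struck by lightning at a small rate $\lambda$. A stroke makes the whole occupied cluster of the vertex vacant. The model is a standard example of self-organized criticality. The heuristic is that, as $\lambda\downarrow0$, finite clusters are no longer struck, whereas infinite clusters burn as soon as they form. The system would then be held at a percolation threshold. For this picture to be consistent, fires must occur arbitrarily soon after the critical time, and a burnt graph must be able to regrow an infinite cluster arbitrarily quickly.

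J.\ van den Berg and R.\ Brouwer \cite{BB} isolated this requirement in a static model, self-destructive percolation. One removes the infinite clusters from a percolation configuration with parameter $p>p_c$ and then adds an independent configuration with parameter $\delta$. R.\ Graf \cite{Graf} proved that on regular rooted trees a dynamic version of this model is the limit of forest-fire processes with exponentially small lightning rate, up to a time shortly after the first fire. Following \cite{ADKS}, a graph is said to \textbf{recover from fires} if the value of $\delta$ needed to create a new infinite cluster tends to $0$ as $p\downarrow p_c$. The following is known.

\begin{enumerate}
\item The square lattice does not recover, as was shown by D.\ Kiss, I.\ Manolescu and V.\ Sidoravicius \cite{KMS}. As a consequence, the limit process described above does not exist there.
\item The binary tree recovers \cite{BB}. So does every unimodular transitive non-amenable graph, by work of D.\ Ahlberg, V.\ Sidoravicius and J.\ Tykesson \cite{AST}.
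\item Bond percolation on $\Z^d$ recovers for large $d$, by work of D.\ Ahlberg, H.\ Duminil-Copin, G.\ Kozma and V.\ Sidoravicius \cite{ADKS}. In view of \cite{FH}, $d\ge11$ suffices.
\end{enumerate}

The proof in \cite{ADKS} needs a critical cluster to reach distance $n$ with probability at most $n^{-1-c}$. As its authors point out, this probability is at least $c/n$ for $d=3$, and they leave that case open. Recovery for all $d\geq3$ is predicted by Conjecture~1 of \cite{AST}, and it is described in \cite{RSY} as the first step towards a construction of the limit process on $\Z^d$. The weaker question of whether the complement of the infinite cluster has an infinite component for some $p>p_c$ was studied in \cite{GHK} and \cite{BDNS}, where it is answered in high dimensions.

In this paper we prove recovery in dimension three, by an argument which also covers the higher dimensions.

\subsection{The pure growth process}

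Let $d\ge3$. To treat site and bond percolation together, we let $\LL$ be either the nearest-neighbour lattice $\Z^d$ or its line graph, and we always consider site percolation on $\LL$. A vertex of the line graph is identified with the midpoint of its edge. We write $\dist$ for graph distance and $B(x,n)$ for the ball of radius $n$ around $x$. In both cases
\begin{equation}\label{eq:dist}
\|x-y\|_\infty\le\dist(x,y)\le d\|x-y\|_\infty+1 .
\end{equation}
A configuration is identified with its set of occupied vertices.

\begin{defn}
Let $U_x$, $x\in\LL$, be independent and uniform on $[0,1]$. The family $\omega_p:=\{x:U_x\le p\}$, $p\in[0,1]$, is called the \textbf{pure growth process}. We denote by $O_p$ the union of the infinite clusters of $\omega_p$, and we put $\theta(p):=\PP[x\in O_p]$ and $p_c:=\inf\{p:\theta(p)>0\}$.
\end{defn}

With $p=1-e^{-t}$, the set $\omega_p$ is the state at time $t$ of a forest in which nothing burns. We define $t_c$ by $p_c=1-e^{-t_c}$. We use one fact about the critical point, namely
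\begin{equation}\label{eq:theta}
\theta(p_c)=0 .
\end{equation}
G.\ Kozma and S.\ Nitzan \cite{KN} reduced \eqref{eq:theta} to a connection inequality, which was proved in 2026. For bond percolation in all dimensions see \cite{Led,BR,Gou}. For site and bond percolation on $\Z^3$ see \cite{OAI}, and for site percolation see also \cite{BL}. We assume \eqref{eq:theta} whenever we work on $\LL$. Our results therefore hold wherever it is known, and in particular for both models on $\Z^3$.

\subsection{Statement of the main results}

\begin{thm}\label{thm:main}
Let $d\ge3$, $q\in(p_c,1)$ and $\ell\in\N_0$. Then there exists $p\in(p_c,q)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, $\omega_q$ contains an infinite path which stays at distance greater than $\ell$ from $O_p$.
\item The same holds if $\omega_q$ is replaced by a percolation with parameter $q$ which is independent of $\omega_p$.
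\end{enumerate}
\end{thm}

Since $O_p$ increases with $p$, both conclusions persist when $p$ is decreased.

Theorem~\ref{thm:main} rests on a statement about the way in which large clusters meet. In the simplest case, one looks at the vertices which lie within a fixed distance $s$ of two distinct large clusters. We also need to allow the distance to be random.

\begin{defn}
Let $\omega$ be a configuration on a graph with vertex set $V$, let $r\in\N$ and let $\mc N\subset V\times\N$. A cluster of $\omega$ is \textbf{large} if its diameter, in the metric of the whole graph, exceeds $2r$. A \textbf{contact chain} is a sequence $(y_0,\rho_0),\dots,(y_N,\rho_N)$ in $\mc N$ such that each ball $B(y_i,\rho_i)$ meets two distinct large clusters and consecutive balls intersect. The chain \textbf{leads from $x_0$ beyond distance $n$} if its first ball contains $x_0$ and its last ball is not contained in $B(x_0,n)$.
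\end{defn}

\begin{thm}\label{thm:contact}
For all $\Delta\ge2$ and $p_0\in(0,1)$ there exists $M>0$ such that, for every $A\ge1$ and every function $\vartheta:\N\to[0,1]$ tending to $0$, there exists $r\in\N$ with the following property.

Let $G$ be an infinite connected graph with degrees at most $\Delta$. Let $\omega$ be site percolation on $G$ with parameter at least $p_0$, and suppose that for all $x$ and $n$ the cluster of $x$ reaches distance $n$ from $x$ with probability at most $\vartheta(n)$. Let $\mc N$ be a random set, independent of $\omega$, such that for distinct pairs $(y_i,\rho_i)$
\begin{equation}\label{eq:noise}
\PP\bigl[(y_1,\rho_1),\dots,(y_k,\rho_k)\in\mc N\bigr]\le\prod_{i=1}^k Ae^{-M\rho_i}.
\end{equation}
Then for all $x_0$ and $n$,
\[
\PP[\text{some contact chain leads from $x_0$ beyond distance $n$}]\le4\cdot2^{-n/r}.
\]
\end{thm}

The deterministic set $\mc N=V\times\{s\}$ satisfies \eqref{eq:noise} with $A=e^{Ms}$. On $\LL$, the vertices within distance $s$ of two distinct large clusters thus form a set with exponentially small components, uniformly for $p\in[p_c/2,p_c]$. No rate of decay is required of $\vartheta$. This matters for $d=3$. There the set of macroscopically pivotal vertices is expected to have dimension about $1.14$, so curves cannot be excluded by counting their points.

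We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:contact} in Section~\ref{sec:contact}. First we explain what Theorem~\ref{thm:main} says about fires.

\subsection{Interpretation in terms of self-destructive percolation}

\begin{defn}
Let $\xi_\delta$ be a percolation with parameter $\delta$, independent of $\omega_p$. The configuration $(\omega_p\setminus O_p)\cup\xi_\delta$ is called \textbf{self-destructive percolation}. Let $\theta(p,\delta)$ be the probability that a given vertex lies in an infinite cluster of it, and let $\delta_c(p):=\inf\{\delta:\theta(p,\delta)>0\}$.
\end{defn}

\begin{cor}\label{cor:sdp}
Let $d\ge3$. For every $\delta\in(0,1)$,
\[
\lim_{p\downarrow p_c}\theta(p,\delta)=\theta\bigl(p_c+(1-p_c)\delta\bigr)>0 .
\]
In particular $\delta_c(p)\to0$ as $p\downarrow p_c$, so $\LL$ recovers from fires. Moreover, the percolation threshold of the random graph $\LL\setminus O_p$ tends to $p_c$ almost surely as $p\downarrow p_c$.
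\end{cor}

\begin{proof}[Proof given Theorem~\ref{thm:main}]
Put $q:=p_c+(1-p_c)\delta$. We have $\theta(p,\delta)\le\theta(p+(1-p)\delta)$, which tends to $\theta(q)$ because $\theta$ is right-continuous.

For $p\in(p_c,q)$ we have $(q-p)/(1-p)\le\delta$. Hence self-destructive percolation stochastically dominates $\omega_q\setminus O_p$. By Theorem~\ref{thm:main}(i), for some $p_1>p_c$ there is a.s.\ an infinite path in $\omega_q\setminus O_{p_1}$. The infinite cluster of $\omega_q$ is unique \cite{BK}, so a given vertex of $O_q$ is joined to this path by a finite path in $\omega_q$. By \eqref{eq:theta} and right-continuity, $O_p$ decreases a.s.\ to the empty set as $p\downarrow p_c$. Both paths therefore avoid $O_p$ when $p$ is close to $p_c$, which gives $\liminf_{p\downarrow p_c}\theta(p,\delta)\ge\theta(q)$.

The last assertion follows from Theorem~\ref{thm:main}(ii).
\end{proof}

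Now let $\mc T\subset[0,\infty)$ be locally finite, and consider the following forest-fire process. All vertices are vacant at time $0$ and become occupied at rate $1$. At each time in $\mc T$, all infinite clusters become vacant. We say that a \textbf{fire} occurs if there is such a cluster. On the square lattice, \cite{KMS} yields an $\epsilon>0$ such that at most one fire occurs before time $t_c+\epsilon$, however fine $\mc T$ is. In three dimensions fires accumulate at $t_c$, as the heuristic requires.

\begin{cor}
Let $d\ge3$, $\epsilon>0$ and $k\in\N$. There exists $\gamma>0$ such that, if $\mc T$ meets every interval of length $\gamma$ in $[0,\infty)$, then a.s.\ at least $k$ fires occur before time $t_c+\epsilon$.
\end{cor}

\begin{proof}[Proof given Theorem~\ref{thm:main}]
Write $\omega(t)$ and $O(t)$ for the sets $\omega_p$ and $O_p$ with $p=1-e^{-t}$, generated by the same growth events. Choose $t_c+\epsilon>t_0>\dots>t_{2k}>t_c$ such that each $\omega(t_i)\setminus O(t_{i+1})$ has an infinite cluster. Let $\gamma$ be smaller than all the gaps $t_{i-1}-t_i$.

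For odd $i$, take $t\in\mc T\cap(t_i,t_{i-1})$. If no fire occurs in $(t_{i+1},t)$, then every vertex burnt before $t$ lies in $O(t_{i+1})$. So $\omega(t_i)\setminus O(t_{i+1})$ is occupied just before $t$, and a fire occurs at $t$. Each of the $k$ disjoint intervals $(t_{i+1},t_{i-1})$, $i$ odd, thus contains a fire.
\end{proof}

The last assertion of Corollary~\ref{cor:sdp} is the upper bound in Conjecture~1 of \cite{AST}. That conjecture also asserts that the threshold of $\LL\setminus O_p$ is strictly larger than $p_c$, which we do not address. We obtain no rate for $\delta_c(p)$, and the existence of the process with instantaneous burning on $\Z^d$ remains open.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Section~\ref{sec:tools} collects standard facts. Section~\ref{sec:core} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:contact}.

\subsection{Properties of the pure growth process and a topological fact}\label{sec:tools}

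Points $z,z'\in\Z^d$ are \textbf{$*$-adjacent} if $\|z-z'\|_\infty=1$. We use the following results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{f:sharp} For $u<p_c$, the probability that the cluster of $x$ in $\omega_u$ reaches distance $n$ decays exponentially in $n$ \cite{AB,Men}.
\item\label{f:GM} Let $q_0>p_c$, and measure diameters in $\|\cdot\|_\infty$. With probability tending to $1$ as $m\to\infty$, the box $[-m,m]^d$ contains a path in $\omega_{q_0}$ of diameter at least $m$, and $\omega_{q_0}\cap[-4m,4m]^d$ has exactly one cluster of diameter at least $m$. This follows from \cite{GM}; see \cite[Section~7.4]{Gri} and, for site percolation, \cite{PP}.
\item\label{f:DP} For every $\varepsilon>0$ there is $c>0$ such that the following holds for site percolation on $\Z^d$ with parameter close enough to $1$ and for all large $n$. With probability at least $1-e^{-cn^{d-1}}$, a cube of side $n$ contains a connected occupied set with at least $(1-\varepsilon)n^d$ vertices \cite[Theorem~1.1]{DP}.
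\item\label{f:hex} (Hex theorem \cite{Gale}.) If each point of a cube in $\Z^3$ carries one of the labels $1,2,3$, then for some $i$ a $*$-path of points labelled $i$ joins the two faces perpendicular to the $i$th axis.
\end{enumerate}

\begin{lem}\label{lem:block}
Let $q_0>p_c$. There exist $c_0>0$ and arbitrarily large $L\in\N$ for which there is an event $H$, depending only on the vertices in $[-2L,2L]^d$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For percolation with parameter $q_0$, the event $H$ fails with probability at most $e^{-c_0L^2}$.
\item Let $H_z$ be the translate of $H$ by $Lz$. If $H_z$ occurs for all $z$ on an infinite $*$-path, then the union of the corresponding boxes $Lz+[-2L,2L]^d$ contains an infinite occupied path.
\end{enumerate}
\end{lem}

\begin{proof}
Call $v\in\Z^d$ good if the translate by $mv$ of the event in \ref{f:GM} occurs. The distinguished clusters of two neighbouring good points intersect. Goodness has a fixed range of dependence. By \cite{LSS}, we can therefore fix $m$ so large that the good points dominate a site percolation to which \ref{f:DP} applies with $\varepsilon=2^{-d-2}$.

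For large $n$ let $L:=mn$, and let $H$ be the event that $\{-n,\dots,n-1\}^d$ contains a connected set of at least $(1-\varepsilon)(2n)^d$ good points. Then (i) holds because $d-1\ge2$. For $*$-adjacent $z$ and $z'$, the two translates of this cube share at least $n^d>2\varepsilon(2n)^d$ points, so the two connected sets intersect. This gives (ii).
\end{proof}

\subsection{The core of the proof of Theorem \ref{thm:main}}\label{sec:core}

The plan is to cover the obstacles by two sets, each with small components. We view the slightly supercritical configuration as a slightly subcritical one together with a sparse set of extra vertices. The first set consists of the places where distinct large subcritical clusters meet, and it is controlled by Theorem~\ref{thm:contact}. What remains of the obstacles splits into parts which each follow a single subcritical cluster. By the Hex theorem, two such sets cannot block a path in three dimensions.

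\medskip
\emph{Step 1: Choice of constants.} We may assume $\ell\ge1$. Fix $q_0\in(p_c,q)$. We apply Theorem~\ref{thm:contact} to $\LL$ with $p_0:=p_c/2$ and with $\vartheta(n)$ the probability that the cluster of a vertex in $\omega_{p_c}$ reaches distance $n$. This tends to $0$ by \eqref{eq:theta}. Let $M$ be the resulting constant. Put
\[
s:=5dL,\qquad \kappa:=9^{-d}e^{-Ms},
\]
where $L\ge\ell$ is as in Lemma~\ref{lem:block} and so large that $\exp(-5^{-d}c_0L^2)\le\kappa/2$. Let $r$ be given by Theorem~\ref{thm:contact} for $A:=e^{Ms}$.

Let $\omega$, $\Gamma$ and $\zeta$ be independent percolations on $\LL$ with parameters $u$, $h$ and $q_0$, where $h$ and $u$ are chosen below. Large clusters will always be clusters of $\omega$. For $z\in\Z^d$, let $\Lambda_z$ be the set of vertices in $Lz+[-3L,3L]^d$. Call $z$ \textbf{bad} if $H_z$ fails for $\zeta$, or if $\Lambda_z$ is within distance $2r+1$ of $\Gamma$.

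Let $S\subset\Z^d$ be finite. It has a subset of size at least $5^{-d}|S|$ on which the events $H_z$ are independent. So all points of $S$ are bad for the first reason with probability at most $(\kappa/2)^{|S|}$. The second reason has a range of dependence which does not depend on $h$, and its probability tends to $0$ with $h$. For small $h$ it therefore obeys the same bound. The two reasons are independent, so
\begin{equation}\label{eq:peierls}
\PP[\text{all points of $S$ are bad}]\le\kappa^{|S|}.
\end{equation}
Fix such an $h>0$, which also satisfies $p_c+h<q$ and $(1-q)/(1-h)\le1-q_0$. Then fix $u\in[p_c/2,p_c)$ such that $p:=1-(1-u)(1-h)>p_c$. Note that $p<q$.

Let $W$ be the union of the clusters of $\omega\cup\Gamma$ which meet $\Gamma$. In Steps 2 and 3 we prove
\begin{equation}\label{eq:goal}
\PP[\zeta\text{ contains an infinite path at distance greater than $\ell$ from }W]\ge\tfrac12 .
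\end{equation}
Call $z$ \textbf{free} if it is not bad and $\Lambda_z$ meets no large cluster. Every vertex of $W$ lies in a large cluster or within distance $2r+1$ of $\Gamma$. Hence $\Lambda_z\cap W=\emptyset$ if $z$ is free. By Lemma~\ref{lem:block}(ii), it suffices to find an infinite $*$-path of free points.

\medskip
\emph{Step 2: Two types of obstacles.} Partition $\Z^d$ into \textbf{cells}: the $*$-components of the set of bad points, and the singletons which are not bad. A given point lies in at most $9^{dk}$ $*$-connected sets of size $k$. By \eqref{eq:peierls}, the size of its cell has an exponential tail.

For a cell $C$, let $\hat C$ be the union of the $\Lambda_z$ over all $z$ in $C$ or $*$-adjacent to $C$. A point is of \textbf{type 1} if its cell $C$ is such that $\hat C$ meets at least two large clusters. It is of \textbf{type 2} if it is neither of type 1 nor free. All other points are of \textbf{type 3}; they are free. We claim that there are $c_1,c_2>0$ such that for $i=1,2$ and all $z$ and $m$,
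\begin{equation}\label{eq:types}
\PP[\text{a $*$-path of type $i$ leads from $z$ to $\|\cdot\|_\infty$-distance at least $m$}]\le c_1e^{-c_2m}.
\end{equation}

Consider first $i=1$. Let $y(z):=Lz$ for site percolation and $y(z):=Lz+e_1/2$ for bond percolation. Put $y(C):=y(z)$, where $z$ is the lexicographically first point of $C$. By \eqref{eq:dist}, $\hat C\subset B(y(C),s|C|)$. Let
\[
\mc N:=\{(y(C),s|C|):C\text{ is a cell}\}.
\]
This set is independent of $\omega$. Distinct pairs in $\mc N$ come from disjoint cells, and cells with more than one point are bad. In \eqref{eq:noise}, we bound the contribution of a pair $(y,s)$ by $1=Ae^{-Ms}$. By \eqref{eq:peierls}, each pair $(y,sk)$ with $k\ge2$ contributes a factor at most $(9^d\kappa)^k=e^{-Msk}$. So \eqref{eq:noise} holds. The cells along a $*$-path of type 1 give a contact chain. If the path reaches distance $m$, the chain leads from $y(z)$ beyond distance $mL-1$. Thus \eqref{eq:types} follows from Theorem~\ref{thm:contact}.

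Now let $i=2$, and stop the path when it first reaches distance $m$. Outside an event of exponentially small probability, all cells within distance $m$ of $z$ have at most $m/10$ points. The path then visits several cells. Suppose that two consecutive points lie in different cells $C$ and $C'$. They are not both bad, so one of them, say $w$, is neither bad nor free. Then $\Lambda_w$ meets a large cluster, and this cluster meets both $\hat C$ and $\hat C'$. Along the path, each $\hat C$ meets at most one large cluster. Hence a single large cluster meets all of them. This cluster comes within $\|\cdot\|_\infty$-distance $(m/10+4)L$ of $Lz$ and has diameter at least $(4m/5-8)L$. Now \eqref{eq:types} follows from \ref{f:sharp}.

\medskip
\emph{Step 3: An infinite free path.} We work in $\Z^3\times\{0\}^{d-3}$. Consider the cone
\[
\mc C:=\{z: z_3\ge0,\ |z_1|\le n+z_3,\ |z_2|\le n+z_3\}.
\]
By \eqref{eq:types} we can fix $n\ge6$ so that the following holds with probability at least $1/2$: for no $z\in\mc C$ does a $*$-path of type 1, or one of type 2, lead from $z$ to distance at least $(n+z_3)/3$. Suppose that this event occurs.

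For $N\ge n$, label the cube $[-N,N]^2\times[0,2N]$ as follows. Points of $\mc C$ are labelled by their type. Points with $|z_1|>n+z_3$ get label $1$, and all remaining points get label $2$.

Suppose that $i\in\{1,2\}$ and that a $*$-path with label $i$ joins the faces $z_i=\pm N$. It contains a point $z$ with $z_i=0$, and this point lies in $\mc C$. Follow the path from $z$. If it reaches a face without leaving $\mc C$, it has travelled a distance at least $N\ge(n+z_3)/3$. Otherwise it first leaves $\mc C$ at a point $z'$ with $|z'_i|>n+z'_3$. Then $\|z'-z\|_\infty>(n+z_3)/2$, so the preceding point is at distance at least $(n+z_3)/3$ from $z$. Both cases are excluded.

By \ref{f:hex}, a $*$-path of type 3 joins the finite set $\mc C\cap\{z_3=0\}$ to height $2N$. Since $N$ is arbitrary, there is an infinite $*$-path of free points. This proves \eqref{eq:goal}.

\medskip
\emph{Step 4: Conclusion.} The events in Theorem~\ref{thm:main} are translation invariant, so it suffices to show that they have positive probability. The configuration $\omega\cup\Gamma$ has the law of $\omega_p$. Its infinite clusters lie in $W$, because all clusters of $\omega$ are finite. Hence \eqref{eq:goal} proves (ii).

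For (i), let $\omega'$ and $\chi$ be further independent percolations with parameters $u$ and $h'$, where $(1-p)(1-h')=1-q$. The percolation $\omega'\cup\chi$ is independent of $(\omega,\Gamma)$ and has parameter $1-(1-q)/(1-h)\ge q_0$. So \eqref{eq:goal} holds with $\omega'\cup\chi$ in place of $\zeta$.

Let $\omega''$ agree with $\omega$ within distance $1$ of $W$, and with $\omega'$ elsewhere. Given $\Gamma$, the set $W$ is found by an exploration which examines $\omega$ exactly on the vertices within distance $1$ of $W$. Hence $(\omega'',\Gamma,\chi)$ has the same law as $(\omega,\Gamma,\chi)$, and it gives the same set $W$. The pair $(\omega''\cup\Gamma,\ \omega''\cup\Gamma\cup\chi)$ has the law of $(\omega_p,\omega_q)$. The infinite clusters of its first member lie in $W$, and the path in \eqref{eq:goal} is occupied in its second member. This proves (i).\qed

\section{Proof of Theorem \ref{thm:contact}}\label{sec:contact}

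We first outline the argument. A randomized search records a finite set $F$ of occupied vertices, coloured according to their clusters, and moves a marker along the chain. If we occupy a small set $Q$ on the chain, different colours become linked. We show that the search can then locate $Q$ at a bounded cost, however far $Q$ is from the marker. There will be $K$ possible sets $Q$, one for each of $K$ length scales. For large $K$, every advance of the marker therefore gains a factor $2$.

This works when the large clusters near the marker fall into small pieces after $F$ is removed. If they do not, there is a long occupied path which avoids $F$. Such a path is unlikely, and this pays for adding it to $F$.

The location of $Q$ is a quantitative descendant of the trifurcation argument of Burton and Keane \cite{BK}. Related ideas give the repulsion of infinite clusters in \cite{HPS,Tim}. The walks below, which avoid dead ends, go back to Knuth \cite{Knu}. Cutsets are counted by means of a random procedure which finds each of them with controlled probability in \cite{EST}.

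\subsection{Transcripts and their total weight}\label{sec:transcripts}

We fix the constants as follows:
\[
\beta:=\Delta^{100\Delta}p_0^{-10},\qquad e^M:=4\beta\Delta^{104},\qquad \pi(\rho):=Ae^{-M\rho},\qquad K:=\lceil24A\rceil .
\]
Choose an integer $\lambda_1\ge200$ with $2A\,2^{-\lambda_1/100}\le1/6$. Then choose integers $\lambda_2,\dots,\lambda_{3K+1}$ successively, with $\lambda_{m+1}\ge4\lambda_m$ and
\begin{equation}\label{eq:scales}
2\beta\,\Delta^{2\lambda_m+1}\,\vartheta(\lambda_{m+1}-2\lambda_m)\le\frac1{18K},\qquad 1\le m\le3K.
\end{equation}
Put $r:=\lambda_{3K+1}$. A ball of radius $k$ has at most $\Delta^{k+1}$ vertices, and a given vertex lies in at most $\Delta^{2k}$ connected sets of size at most $k$.

A \textbf{state} consists of a finite coloured vertex set $F$, a finite vertex set $D$ disjoint from $F$, and a vertex $x$, the \textbf{marker}. In the initial state $F=D=\emptyset$ and $x=x_0$. We order $F$ by distance from $x$, breaking ties by a fixed enumeration of the vertices.

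Fix a state and a configuration $\eta$. A vertex is \textbf{usable} if it lies in $\eta\setminus(F\cup D)$. Let $T$ be a subset of $F$ or a sphere. A \textbf{walk} from $v_0$ to $T$ is a self-avoiding path $v_0,\dots,v_m$, $m\geq 1$, which meets $T$ only in $v_m$, and in which $v_1,\dots,v_m$ are usable, except for $v_m$ if $T\subset F$. A vertex $v$ is an \textbf{option} at $v_i$ if $v_0,\dots,v_i,v$ is an initial segment of a walk to $T$, possibly the whole of it. The \textbf{weight} of a walk is the product over $0\le i<m$ of the reciprocal of the number of options at $v_i$. A path which is not a walk has weight $0$.

The weight is the probability of obtaining the path by choosing a uniform option at each step. So the weights of all paths from $v_0$ to $T$ sum to at most $1$. A vertex $f\in F$ is \textbf{live} if there is a walk from $f$ to the vertices of $F$ whose colour differs from that of $f$.

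We now define three operations. Each consists of some data which determine a new state. It has a weight, which depends on $\eta$, and a \textbf{score}, which does not.

\begin{description}[font=\normalfont]
\item[{[ARM]}] The data are a level $m\le3K$, a vertex $z\in B(x,2\lambda_m)\setminus(F\cup D)$, a path $P$ from $z$ to the sphere of radius $\lambda_{m+1}$ around $x$, and optionally a path $P'$ from $z$ to $F$. The paths are added to $F$. The new vertices receive the colour of the last vertex of $P'$, or a new colour if $P'$ is absent.

The weight is $1_{\{z\in\eta\}}$ times the weights of the paths, both taken in the old state. The score is $\beta$.

\item[{[JUMP]}] The data are a radius $\rho>\lambda_1/100$, a centre $y\in B(x,101\rho)$ and a new marker $x'\in B(y,\rho)$. The weight is $1$ and the score is $2^\rho\pi(\rho)$.

\item[{[JOIN]}] The data begin with two paths. The path $P_1$ leads from a vertex $f\in F$ to the vertices of $F$ of other colours. The path $P_2$ leads from one of the two endpoints of $P_1$ to the vertices of $F$ whose colour differs from that of this endpoint. The paths must have a common interior vertex. Let $y^*$ be the last one along $P_2$.

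The further data are a radius $\rho$, a centre $y$ and a new marker $x'$, both in $B(y^*,4\rho)$, a connected set $Q\ni y^*$ which is disjoint from $F\cup D$ and has at most $10\rho$ vertices, and a subset $Q^\circ\subset Q$.

The vertices of $P_1$ and then of $P_2$ which lie outside $F\cup Q$ are added to $F$. Those before the first visit of the path to $Q$ receive the colour of its first vertex, and the others receive the colour of its last vertex. The set $Q\setminus Q^\circ$ is added to $D$. Finally we go through $Q^\circ$ in a fixed order. For each $z\in Q^\circ$ not yet in $F$, the data include a path $P_z$ from $z$ to $F$, which is added to $F$ with the colour of its last vertex.

The weight is the product of the indicator that no vertex before $f$ is live, the weights of $P_1$ and $P_2$ in the old state, and, for each $P_z$, the indicator $1_{\{z\in\eta\}}$ and the weight of $P_z$ in the current state. The score is $2\beta^\rho\pi(\rho)/K$.
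\end{description}

A \textbf{transcript} $\tau$ is a finite sequence of operations, starting from the initial state. Let $w_\tau(\eta)$ be the product of their weights and $b(\tau)$ the product of their scores.

\begin{lem}\label{lem:total}
We have $\sum_\tau b(\tau)\,\EE[w_\tau(\omega)]\le2$.
\end{lem}

\begin{proof}
Fix $\tau$, with final state $(F,D,x)$. It suffices to show that the extensions of $\tau$ by one operation together contribute at most $\frac12b(\tau)\EE[w_\tau(\omega)]$.

Numbers of options increase with $\eta$, and not being live is a decreasing event. Hence $w_\tau(\eta)$ is a decreasing function of $\eta$ multiplied by the indicator that certain recorded vertices are occupied. All recorded vertices lie in $F\cup D$. So, given the configuration on $F\cup D$, the function $w_\tau$ is decreasing in the remaining vertices.

Consider [ARM] with given $m$ and $z$. The weights sum to at most $2\cdot1_{E_z}$, where $E_z$ is the event that a path of usable vertices joins $z$ to the sphere. This event is increasing and does not depend on $F\cup D$. By the Harris inequality,
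\[
\EE[w_\tau(\omega)1_{E_z}]\le\vartheta(\lambda_{m+1}-2\lambda_m)\,\EE[w_\tau(\omega)].
\]
By \eqref{eq:scales}, these extensions contribute a factor at most $1/6$.

For [JUMP] with given $\rho$ there are at most $\Delta^{104\rho}$ choices. The contribution is at most $A\sum_{\rho>\lambda_1/100}2^{-\rho}\le1/6$.

For [JOIN], only the first live vertex can serve as $f$. So for fixed $\eta$ the weights of $(f,P_1,P_2)$ sum to at most $2$. Given these data and $\rho$, there are at most $\Delta^{10\rho}\Delta^{20\rho}2^{10\rho}\le\Delta^{40\rho}$ choices of $(y,x',Q,Q^\circ)$. For each choice, the weights of the paths $P_z$ sum to at most $1$. The contribution is at most
\[
\frac4K\sum_{\rho\geq 1}\pi(\rho)\bigl(\beta\Delta^{40}\bigr)^\rho\le\frac{4A}K\le\frac16 .\qedhere
\]
\end{proof}

\subsection{A random transcript which follows the chain}\label{sec:encoder}

All clusters of $\omega$ are a.s.\ finite. Fix $\omega$ and $\mc N$ for which some contact chain leads from $x_0$ beyond distance $n$. We construct a random transcript. Every choice which is not declared to be random is made by a fixed rule.

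Take a chain with $N$ minimal, and write $B_i:=B(y_i,\rho_i)$. The pairs $(y_i,\rho_i)$ are then distinct, and $B_i\cap B_j=\emptyset$ for $|i-j|\ge2$. Choose $x_i\in B_{i-1}\cap B_i$ for $1\le i\le N$, and $x_{N+1}\in B_N\setminus B(x_0,n)$. Choose $u_i,v_i\in B_i$ in distinct large clusters. Let $Y_i\subset B_i$ be a union of geodesics from $y_i$ to $x_i$, $x_{i+1}$, $u_i$ and $v_i$, so that $|Y_i|\le5\rho_i$. Put $R_i:=Y_i\cup Y_{i+1}$, where $Y_{N+1}:=\emptyset$. The sets $Y_i$ and $R_i$ are connected.

Let $\mc L$ be the union of the large clusters. The construction keeps an index $i^*$, initially $0$, and maintains the following properties.
\begin{enumerate}[label=(I\arabic*)]
\item\label{i:col} We have $F\subset\mc L$ and $D\cap\mc L=\emptyset$. Two vertices of $F$ have the same colour if and only if they lie in the same cluster.
\item\label{i:ind} The marker is $x=x_{i^*}$. The sets $Q$ used so far lie in $\bigcup_{i<i^*}B_i$. The pairs $(y,\rho)$ used so far are distinct members of the chain with indices less than $i^*$.
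\end{enumerate}

A \textbf{piece} is a connected component of $\mc L\setminus F$. Let $S$ be a connected subset of a piece. A \textbf{leg} from $v$ through $S$ to a set $T'$ is a random self-avoiding path from $v$ which has its interior vertices in $S$ and stops on reaching $T'$. At each step it chooses uniformly among the neighbours with which it can still be completed.

Put $a_i:=\max\{\lambda_1,\dist(x,x_i)\}$. We repeatedly apply the first of the following rules that is applicable.

\begin{enumerate}[label=\emph{Rule \arabic*.},leftmargin=*]
\item If $\dist(x,x_{N+1})\le r$, stop.
\item If $\rho_i>a_i/100$ for some $i\in\{i^*,\dots,N\}$, perform [JUMP] with $(y,\rho)=(y_i,\rho_i)$ and $x'=x_{i+1}$. Set $i^*:=i+1$.
\item If, for some $m\le3K$, a piece $S$ contains both a vertex $z\in B(x,2\lambda_m)$ and a vertex at distance $\lambda_{m+1}$ from $x$, perform [ARM]. The path $P$ is a leg from $z$ through $S$ to the vertices of $S$ at distance $\lambda_{m+1}$ from $x$. The path $P'$ is a leg from $z$ through $S$ to $F$; it is absent if the cluster of $z$ does not meet $F$.
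\item Otherwise perform [JOIN] as described below.
\end{enumerate}

Suppose that Rule 4 applies. Since Rule 3 does not apply and no large cluster fits into $B(x,r)$, we have for all $m\le3K$:
\begin{equation}\label{eq:sat}
\text{every piece meeting $B(x,2\lambda_m)$ lies in $B(x,\lambda_{m+1}-1)$ and is adjacent to $F$.}
\end{equation}
Since Rule 2 does not apply, $\rho_i\le a_i/100$ and $a_{i+1}\le1.02\,a_i$ for $i^*\le i\le N$. Writing $R_i^+$ for $R_i$ together with its neighbours, we obtain
\begin{equation}\label{eq:small}
R_i^+\subset B(x_i,a_i/10),\qquad i^*\le i\le N .
\end{equation}

A set \textbf{touches} a cluster if it meets it or is adjacent to it. A component of $R_i\setminus F$ is \textbf{admissible} if it touches two distinct large clusters. Every $R_i$ has an admissible component. Indeed, a path in $Y_i$ from $u_i$ to $v_i$ contains a nonempty stretch outside $\mc L$ between two distinct large clusters, and this stretch avoids $F$.

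A set $Q$ disjoint from $F$ is \textbf{attached} to $f\in F$ if some path from $f$ to $Q$ has all its interior vertices in $\mc L\setminus F$. For $2\le k\le3K-1$, let $j_k$ be the largest $i\in\{i^*,\dots,N\}$ such that an admissible component of $R_i\setminus F$ is attached to a vertex of $F\cap B(x,\lambda_k)$.

\begin{lem}\label{lem:levels}
The index $j=j_k$ exists and satisfies $i^*<j<N$ and $R_j^+\subset B(x,2\lambda_{k+1})$. If $k\ge3$, then $R_j$ is disjoint from $B(x,2\lambda_{k-2})$.
\end{lem}

\begin{proof}
Let $i$ be the largest index with $\dist(x,x_i)\le\lambda_{k-1}$. We have $i\le N$ because Rule 1 does not apply, and $i>i^*$ because $\dist(x,x_{i^*+1})\le\lambda_1/50$. By \eqref{eq:small}, an admissible component of $R_i\setminus F$ meets or is adjacent to a vertex of $\mc L\cap B(x,2\lambda_{k-1})$. This vertex lies in $F$ or in a piece. By \eqref{eq:sat}, the component is attached to a vertex of $F\cap B(x,\lambda_k)$. So $j$ exists and $j\ge i$.

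By \eqref{eq:sat}, any set attached to a vertex of $F\cap B(x,\lambda_k)$ meets $B(x,\lambda_{k+1})$. Hence \eqref{eq:small} gives $a_j\le\frac{10}9\lambda_{k+1}$ and $R_j^+\subset B(x,2\lambda_{k+1})$. This ball does not contain $x_{N+1}$, so $j<N$.

Finally, $j\ge i$ implies $\dist(x,x_{j+1})>\lambda_{k-1}$. If $k\ge3$, then \eqref{eq:small} gives $\dist(x,x_j)=a_j>\frac{10}{11}\lambda_{k-1}$. So $R_j$ is at distance greater than $\frac9{11}\lambda_{k-1}>2\lambda_{k-2}$ from $x$.
\end{proof}

We choose $k$ uniformly at random from the $K$ values $2,5,\dots,3K-1$, and put $j:=j_k$. Let $Q$ be an admissible component of $R_j\setminus F$ which is attached to a vertex of $F\cap B(x,\lambda_k)$. Let $f$ be the first vertex of $F$ to which $Q$ is attached, so that $f\in B(x,\lambda_k)$. We note three consequences of Lemma~\ref{lem:levels}.
\begin{itemize}
\item The $K$ values of $k$ give disjoint sets $Q$.
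\item Since $j>i^*$, the set $Q$ is disjoint from all earlier sets $Q$, and hence from $D$.
\item By \eqref{eq:sat}, every large cluster touched by $Q$ meets $F$, and so has a colour.
\end{itemize}

A \textbf{branch} is either a single vertex of $F$ adjacent to $Q$, in which case it is called \textbf{trivial}, or a component of $\mc L\setminus(F\cup Q)$ which is adjacent to both $F$ and $Q$. A branch has the colour of its cluster.

\begin{lem}\label{lem:branches}
There are branches $S_1,S_2,S_3$ with the following properties. The branch $S_1$ is $\{f\}$, or it is non-trivial and adjacent to $f$. The colour of $S_2$ differs from that of $S_1$. The branch $S_3$ is trivial, or it differs from both $S_1$ and $S_2$.
\end{lem}

\begin{proof}
A path which attaches $Q$ to $f$, stopped at its first vertex in $Q$, gives $S_1$. In the same way, every large cluster touched by $Q$ contains a branch. As $Q$ is admissible, there are branches of two colours. This completes the proof if there is a trivial branch.

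Otherwise $Q$ has no neighbour in $F$, so $Q=R_j\supset Y_{j+1}$. Then $Y_{j+1}$ lies in an admissible component of $R_{j+1}\setminus F$. By the maximality of $j$, this component is not attached to $f$. So the pieces containing $u_{j+1}$ and $v_{j+1}$ are not adjacent to $f$, and neither of them contains $S_1$. These two pieces have different colours, and each contains a branch. Let $S_2$ be one of these two branches whose colour differs from that of $S_1$, and let $S_3$ be the other.
\end{proof}

We can now specify the paths. A leg through a trivial branch means a single step from or to its vertex.

The path $P_1$ starts with a leg from $f$ through $S_1$ to $Q$. It continues along a self-avoiding path in $Q$ to a vertex adjacent to $S_2$. It ends with a leg through $S_2$ to the vertices of $F$ which have the colour of $S_2$.

The endpoints of $P_1$ have different colours. Let $e$ be an endpoint whose colour differs from that of $S_3$. Let $S\in\{S_1,S_2\}$ be the branch on the side of $e$, and let $o$ be the first vertex of $Q$ on $P_1$ when $P_1$ is read from $e$. The path $P_2$ starts with a leg from $e$ through $S$ to $\{o\}$. It continues along a self-avoiding path in $Q$ to a vertex adjacent to $S_3$. It ends with a leg through $S_3$ to the vertices of $F$ which have the colour of $S_3$.

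Both paths contain $o$, and the interior of the last leg of $P_2$ avoids $P_1$. Hence $y^*\in Q$.

Let $(y,\rho)$ be whichever of $(y_j,\rho_j)$ and $(y_{j+1},\rho_{j+1})$ has the larger radius, and let $x':=x_{j+2}$. Then $|Q|\le10\rho$ and $y,x'\in B(y^*,4\rho)$. Let $Q^\circ:=Q\cap\mc L$, and let each $P_z$ be a leg from $z$ through its current piece to $F$. These are valid data for [JOIN]. We perform it and set $i^*:=j+2$.

All rules preserve \ref{i:col} and \ref{i:ind}. Rules 2 and 4 increase $i^*$. Rule 3 keeps the marker fixed and adds a vertex of $B(x,r)$ to $F$. So the construction terminates.

For the resulting transcript $\tau$, let $\alpha$ be the number of [ARM] operations and $J$ the number of [JOIN] operations. Let $\sigma$ and $\sigma'$ be the sums of the radii of the [JOIN] and of the [JUMP] operations, respectively. A [JOIN] moves the marker by at most $r$, and a [JUMP] moves it by at most $102\rho\le r\rho$. The marker ends within distance $r$ of $x_{N+1}$, so
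\begin{equation}\label{eq:progress}
J+\sigma'\ge n/r-1 .
\end{equation}

\subsection{The core of the proof of Theorem \ref{thm:contact}}

Let $Q_\tau$ be the union of the sets $Q$ in $\tau$, so that $|Q_\tau|\le10\sigma$. We compare the probability of $\tau$ in the construction above with its weight in the configuration where all these sets are occupied at once. The point is that the loss is bounded per operation on average, whatever the scales $\lambda_m$ are.

\begin{lem}\label{lem:compare}
Given $\omega$ and $\mc N$, the probability that the construction produces $\tau$ is at most
\[
K^{-J}\,\Delta^{4\alpha+100\Delta\sigma}\,w_\tau(\omega\cup Q_\tau).
\]
\end{lem}

\begin{proof}
We may assume that this probability is positive. Put $\eta:=\omega\cup Q_\tau$. The transcript determines the values of $k$ and the legs. Its probability is therefore $K^{-J}$ times the product of the probabilities of all steps of all legs.

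\emph{Step 1: The indicators in $w_\tau(\eta)$ equal $1$.} At any stage, the sets $Q$ of the completed operations lie in $F\cup D$, and $\mc L\setminus F$ is usable. At the start of a [JOIN], its own set $Q$ is usable as well. So all recorded paths are walks in $\eta$. Moreover, every choice available to a leg is an option in $\eta$. For the first leg of $P_1$ or $P_2$, this holds because the path can be completed through $Q$ and a branch of another colour.

It remains to check that in a [JOIN] no vertex $f_0$ before $f$ is live. Such a vertex lies in $B(x,\lambda_k)$. A walk from $f_0$ to another colour must leave the $\omega$-cluster of $f_0$. The first vertex outside this cluster is vacant in $\omega$ and usable in $\eta$. So it belongs to the current set $Q$ or to a later one, $Q'$, and that set is attached to $f_0$. For the current set this contradicts the choice of $f$. A later set $Q'$ is an admissible component of $R_{j'}\setminus F'$ for some $j'>j$ and $F'\supset F$. It therefore lies in an admissible component of $R_{j'}\setminus F$, which is also attached to $f_0$. This contradicts the maximality of $j$.

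\emph{Step 2: Exceptional steps.} Call a step of a leg \textbf{exceptional} if it is the first step of the leg, or if there is an option in $\eta$ which is not available to the leg. Every other step of a leg has the same probability in the construction as in $w_\tau(\eta)$. Every step has weight at least $1/\Delta$. So it suffices to show that the number of exceptional steps, plus the number of steps between the legs inside the sets $Q$, is at most $4\alpha+100\Delta\sigma$.

Let $X$ be the set of vertices of $\mc L$ which lie in or are adjacent to $Q_\tau$. Consider a leg through $S$, where $S$ is a piece or a non-trivial branch. We use the following observation. If a walk in $\eta$ is at a vertex of $S\setminus X$, then its next vertex is in $S$, or is a vertex of $F$ with the colour of $S$. The second alternative cannot occur for the path $P$ of an [ARM] or during the first leg of $P_1$ or $P_2$. For every other leg, it completes the leg.

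Now take an exceptional step from an interior vertex $v$ of the leg. If $v\in X$, we assign the vertex $v$ to this step. Otherwise let $v'$ be an option in $\eta$ which is not available to the leg. By the observation, $v'\in S$. Remove from $S$ the vertices visited so far, and let $Z$ be the component of $v'$ in what remains. The leg cannot be completed through $Z$, but the walk can. By the observation again, $Z$ meets $X$. We assign a vertex of $Z\cap X$ to the step.

The rest of the leg neither enters $Z$ nor passes next to it within $S$, since it runs in a component through which it can be completed. Hence $Z$ is a component of $S$ minus the whole leg, and different steps give different components. So the assigned vertices are distinct elements of $X$, and before the operation they all lie in one piece. After the operation, $F$ contains the leg and, in the case of a [JOIN], the set $Q\cap\mc L$. No two assigned vertices then lie in a common piece. For the leg $P_z$, this is already true once $P_z$ has been added.

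\emph{Step 3: Counting.} Let $\Phi$ be $|X\cap F|$ plus the number of pieces which meet $X$. As $F$ grows, $\Phi$ does not decrease, and it never exceeds $|X|$. By Step 2, the number of exceptional steps of a leg is at most $2$ plus the increase of $\Phi$ during the operation. For a leg $P_z$, we may use the increase caused by $P_z$ alone.

An [ARM] has at most two legs. A [JOIN] has four legs in $P_1$ and $P_2$, and at most $10\rho$ legs $P_z$. Each increase of $\Phi$ is thus counted at most five times, and there are at most $2\alpha+14\sigma$ legs. There are at most $20\sigma$ steps between legs inside the sets $Q$. As $|X|\le10(\Delta+1)\sigma$, the total is at most
\[
5|X|+2(2\alpha+14\sigma)+20\sigma\le4\alpha+(50\Delta+98)\sigma\le4\alpha+100\Delta\sigma .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contact}]
Let $E$ be the event that some contact chain leads from $x_0$ beyond distance $n$. Let $\tau$ be a transcript which the construction can produce. By \ref{i:ind}, its pairs $(y,\rho)$ are distinct, and $\tau$ is produced only if they all belong to $\mc N$. By \eqref{eq:noise}, this has probability at most $\prod\pi(\rho)$, where the product runs over the [JUMP] and [JOIN] operations of $\tau$. Moreover, this event is independent of $\omega$. We also have
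\[
\EE[w_\tau(\omega\cup Q_\tau)]=\EE[w_\tau(\omega)\mid Q_\tau\subset\omega]\le p_0^{-10\sigma}\,\EE[w_\tau(\omega)].
\]
Lemma~\ref{lem:compare} and the definitions of $\beta$ and $b(\tau)$ now give
\begin{align*}
\PP[E,\ \tau\text{ is produced}]
&\le K^{-J}\beta^{\alpha+\sigma}\Bigl(\prod\pi(\rho)\Bigr)\EE[w_\tau(\omega)]\\
&=2^{-J-\sigma'}\,b(\tau)\,\EE[w_\tau(\omega)].
\end{align*}
We sum over $\tau$ and use \eqref{eq:progress} and Lemma~\ref{lem:total}. This yields $\PP[E]\le2^{1-n/r}\cdot2=4\cdot2^{-n/r}$.
\end{proof}

\end{document}
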